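\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\alg{\operatorname{alg}}
\def\ord{\operatorname{ord}}
\def\Gal{\operatorname{Gal}}
\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}
\def\Frac{\operatorname{Frac}}
\def\spec{\operatorname{Spec}}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}

\begin{document}

\title[Arithmeticity of differential equations]{Arithmeticity of differential equations with infinitely many self-correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The differential equations attached to Shimura varieties are preserved by Hecke correspondences, and it has been asked whether geometrically trivial equations with infinitely many self-correspondences can arise in any other way.
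It is shown here that in the hyperbolic case they cannot, whatever the order.
More precisely, a strongly minimal equation of order at least two with infinitely many self-correspondences either is interalgebraic with a generalised Schwarzian equation on an arithmetic quotient of a bounded symmetric domain, or has a finite quotient whose projective models carry no nonconstant differential regular functions.
Consequences for $\aleph_0$-categoricity and for the Poisson Dixmier-Moeglin equivalence are deduced.
One step in the proof is a finiteness theorem for dicritical divisors of foliations by curves in any dimension.
Finally, a trivial strongly minimal equation of order two with infinitely many algebraic solutions is constructed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
A derivation $\delta$ of a complex affine algebra $R$ determines a Poisson bracket on $R[z]$.
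Bell, Launois, Le\'on S\'anchez and Moosa~\cite{BLLM} observed that the Poisson Dixmier-Moeglin equivalence fails for this bracket whenever $\delta$ has a Zariski dense family of proper invariant subvarieties but no rational first integral.
They obtained such a family from the torsion points of a Manin kernel, and proved that it can never consist of hypersurfaces.
One would like to know where such families come from in general.
This article treats the question for the families formed by the algebraic correspondences from a differential equation to itself, which are invariant subvarieties of $\spec(R\otimes R)$.

In this form it is an old problem in the model theory of differential fields.
By Hrushovski and Sokolovi\'c~\cite{HS}, a strongly minimal equation is nonorthogonal to the constants, nonorthogonal to a Manin kernel, or geometrically trivial.
The first two classes are explicit, while the third has no classification.
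It was long hoped that trivial equations would at least be $\aleph_0$-categorical, and so have only finitely many self-correspondences.
Hrushovski proved this in order one (see~\cite{FM}), but Freitag and Scanlon~\cite{FS} showed that it fails for the equation of the $j$-function.
Casale, Freitag and Nagloo~\cite{CFN} then proved that the Schwarzian equation of a genus zero Fuchsian group fails to be $\aleph_0$-categorical exactly when the group is arithmetic.
Shimura varieties of higher dimension give further examples~\cite{BCFN, PS}.
All of these results begin with a lattice and produce an equation.
Whether there must be an arithmetic group in the background is raised in~\cite[Question~2.15]{CFN} and again in~\cite{FLLN}.

Here we begin with the equation and produce the lattice.
Call an equation {\em hyperbolic} if some nonconstant rational function of the initial conditions is bounded by a power of $1/r$ on the solutions that are meromorphic on a disc of radius $r$.
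This holds as soon as a projective model of the equation carries one nonconstant differential regular function (Lemma~\ref{regular}).
Our main result, Theorem~\ref{main}, implies the following for equations whose coefficients generate a differential field of finite transcendence degree:

\begin{quote}
{\em A strongly minimal equation of order at least two that has infinitely many self-correspondences, and whose finite quotients are hyperbolic, is interalgebraic with a generalised Schwarzian equation on an arithmetic locally symmetric variety. Its self-correspondences are Hecke correspondences.}
\end{quote}

\noindent
If the equation has no movable branch points then only the equation itself need be hyperbolic.
Nothing is assumed about its order beyond this, nor about its singularities or its Galois groupoid.
Some hypothesis is needed to exclude Manin kernels.
We do not know whether ours also excludes some trivial equations with infinitely many self-correspondences, so the nonhyperbolic case of the problem remains open (Question~\ref{open}).

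In Section~\ref{sec:poisson} we deduce that, for autonomous equations satisfying the hypothesis, only arithmetic groups can cause $\aleph_0$-categoricity to fail, or the Poisson Dixmier-Moeglin equivalence to fail for some $R^{\otimes m}[z]$.
Over a nonconstant field $\aleph_0$-categoricity can also fail for a different reason.
Theorem~\ref{ball} gives a trivial strongly minimal equation of order two with infinitely many algebraic solutions, and with it a Poisson counterexample in Krull dimension four that does not come from a Manin kernel.

The proof of the main theorem has four stages.
We first show that an equation has only finitely many kinds of movable branch point (Theorem~\ref{finite}).
Together with the finiteness theorem for invariant hypersurfaces in~\cite{BLLM}, this makes all the correspondences unramified over one fixed open set.
Next, we bound them uniformly using the radius of convergence of solutions, which they preserve, and take their closure to obtain a Lie group.
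We then prove that this group is semisimple.
Lastly, we map the equation onto its symmetric space.
The model for the statement is Margulis's commensurator criterion~\cite{Margulis}, which is also used in the proof.
The study of nondiscrete isometry groups of covers follows Nadel~\cite{Nadel} and Farb and Weinberger~\cite{FW}, and our use of discs in the leaves is in the spirit of Brunella~\cite{Brunella}.

Throughout, all differential fields contain $\CC$ and all derivations are $\CC$-linear.

\section{Hyperbolic and modular equations}

\noindent
Let $k\subseteq K$ be differential fields that are finitely generated as fields over $\CC$, and suppose the field of constants of $k$ is $\CC$.
We think of $K$ as generated over $k$ by a generic solution of an equation.
The {\em order} $d$ is the transcendence degree of $K$ over $k$, and $n$ will denote that of $K$ over $\CC$.
The equation is {\em autonomous} if $k=\CC$.

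\begin{definition}
We say $K/k$ is {\em unfibred} if $d\geq 2$ and every differential field between $k$ and $K^{\alg}$ has transcendence degree $0$ or $d$ over $k$.
A {\em self-correspondence} of $K/k$ is a differential $k$-embedding $K\to K^{\alg}$.
\end{definition}

A generic solution of a strongly minimal equation of order at least two generates an unfibred extension.
If $K/k$ is unfibred then every constant of $K^{\alg}$ is algebraic over $k$, and so lies in $\CC$.

\subsection{Hyperbolicity}
Let $b$ be a finite tuple from $k$, let $L\supseteq k$ be a differential field, and let $0<r\leq 1$.
An {\em $r$-solution} of $L$ is a differential $\CC$-embedding $\phi$ of $L$ into the field of meromorphic functions on the disc $|t|<r$, such that $|\phi(b_i)|\leq 1/r$ on this disc for all $i$.
For $s\in L$ set
$$\|s\|_r:=\sup_\phi|\phi(s)(0)|\in[0,\infty],$$
the supremum being over all $r$-solutions.

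\begin{definition}
An element $s\in L$ is {\em tempered} if there are $C$ and $m$ with $\|s\|_r\leq Cr^{-m}$ for all $0<r\leq 1$.
We say $K/k$ is {\em hyperbolic} if, for some $b$, the field $K$ has a tempered element that is transcendental over $k$.
\end{definition}

Enlarging $b$ or $L$ preserves temperedness.

\begin{lemma}
\label{ring}
The tempered elements form a differential $\CC$-subalgebra of $L$ that contains $b$ and is integrally closed in $L$.
Each $\|\cdot\|_r$ is invariant under the differential automorphisms of $L$ over $k$.
\end{lemma}

\begin{proof}
Recentring an $r$-solution at a point of $|t|\leq r/2$ gives an $r/2$-solution.
So $\|\delta s\|_r\leq \frac2r\|s\|_{r/2}$ by Cauchy's estimate.
The rest is immediate.
\end{proof}

There is a purely algebraic test for hyperbolicity.
Given $x=(x_0:\dots:x_\ell)\in\mathbb P^\ell(K)$ with nonzero coordinates, let
$$\mathcal O(x):=\bigcap_{j=0}^\ell k\{x_0/x_j,\dots,x_\ell/x_j\},$$
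where braces denote the differential algebra generated.
Its elements are the {\em differential regular functions} on the projective Kolchin locus of $x$, as studied by Buium~\cite{Buium}.

\begin{lemma}
\label{regular}
If $K/k$ is unfibred and some $\mathcal O(x)$ is not algebraic over $k$, then $K/k$ is hyperbolic.
\end{lemma}

\begin{proof}
The differential ring $\mathcal O(x)$ has transcendence degree $d$ over $k$.
So after rescaling $x$ we may assume that each $x_i$ is integral over $\mathcal O(x)$.
In each chart, write the coefficients of the integral equations as differential polynomials, and let $b$ list the coefficients of these polynomials.

Fix an $r$-solution, regard the $x_i$ as functions of $t$, and put $F=\max_i|x_i|$.
Near any point the coordinates of some chart are holomorphic, so the $x_i$ are holomorphic.
By Cauchy's estimates there is an $m\geq1$ with the following property.
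If $|x_i/x_j|\leq B$ for some $j$ and all $i$ on a subdisc of centre $t_0$ and radius $\rho$, then $F(t_0)\leq C_B\rho^{-m}$.

Now let $t_0$ maximise $(r/2-|t|)^mF(t)$ on $|t|\leq r/2$.
Put $\rho=r/2-|t_0|$ and choose $j$ with $|x_j(t_0)|=F(t_0)$.
We have $F\leq 2^mF(t_0)$ within distance $\rho/2$ of $t_0$.
Hence $|x_j|\geq F(t_0)/2$ within distance $c\rho$, where $c>0$ depends only on $m$.
Taking $B=2^{m+1}$ we get
$$(r/2)^mF(0)\leq\rho^mF(t_0)\leq C_Bc^{-m}.$$
So the $x_i$ are tempered, and they are not all algebraic over $k$.
\end{proof}

\begin{remark}
Suppose $K/k$ is unfibred and is generated by a solution of $\delta x_i=F_i(x_1,\dots,x_d)$, where the $F_i$ are polynomials of the same degree $\geq3$ whose leading forms have no nontrivial common zero.
In the chart with coordinates $z=1/x_j$ and $x_i/x_j$, the homogenised $F_i$ are divisible by $z$ in the differential ring.
Together with $z$ they generate the unit ideal, so $z$ is a unit.
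The $x_i$ are therefore differential regular, and $K/k$ is hyperbolic.

The equation of the $j$-function is also hyperbolic.
An $r$-solution is $y=j(\tau)$ for a M\"obius map $\tau$ from the disc into the upper half plane.
Then $y'^6/y^4(y-1728)^3$ is $\tau'^6$ times a cusp form of weight $12$ in $\tau$, and this is $O(r^{-6})$ by the Schwarz lemma.
\end{remark}

\subsection{Modular equations}
Let $D$ be a bounded symmetric domain with compact dual $\check D$, let $S=\Aut(D)^0$, and let $\Delta\subset S$ be a torsion-free arithmetic lattice.
We call the quasi-projective variety $Y=\Delta\backslash D$ an {\em arithmetic variety}.
A {\em Hecke correspondence} is the image in $Y\times Y$ of the graph of an automorphism of $D$ that commensurates $\Delta$.
Write $J_m$ for spaces of $m$-jets of curves, and $\nabla_my\in J_mY$ for the jet of a point $y$ of $Y$ with coordinates in a differential field.
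The following is due to Scanlon~\cite{Scanlon}; the definability hypothesis made there is supplied by~\cite{KUY}.

\begin{fact}
\label{schwarzian}
For all large $m$ there is a constructible map $\chi_m$ from $J_mY$ to an affine space, whose fibres are the images of the intersections of $J_mD$ with the $S_\CC$-orbits in $J_m\check D$.
The fibres of $\chi:=\chi_m\circ\nabla_m$ do not depend on $m$.
\end{fact}

The equations $\chi(y)=a$ are the {\em generalised Schwarzian equations} on $Y$.
When $Y$ is a curve they are the classical Schwarzian equations of the Fuchsian group $\Delta$.

\begin{definition}
\label{modular}
We say $K/k$ is {\em modular} if there are an arithmetic variety $Y$ and a point $y\in Y(K^{\alg})$ such that
\begin{itemize}
\item[(i)] $K^{\alg}=k\langle y\rangle^{\alg}$,
\item[(ii)] $a:=\chi(y)$ is algebraic over $k$, and $y$ has maximal order over $k$ among the solutions of $\chi=a$, and
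\item[(iii)] for every differential automorphism $g$ of $K^{\alg}$ over $k$, the point $(y,gy)$ lies on a Hecke correspondence.
\end{itemize}
\end{definition}

We can now state the main theorem. Branch divisors are defined in the next section.

\begin{theorem}
\label{main}
Suppose $K/k$ is unfibred and has infinitely many self-correspondences.
Then at least one of the following holds.
\begin{enumerate}
\item $K/k$ is modular. Moreover, $Y$ is a curve if $d=3$.
\item There is a differential field $k\subseteq K_1\subseteq K$, with $[K:K_1]$ finite, such that $K_1/k$ is not hyperbolic. In particular, $\mathcal O(x)$ is algebraic over $k$ for every projective point $x$ over $K_1$.
\end{enumerate}
If $K$ has no branch divisors then one may require $K_1=K$ in~{\rm(2)}.
\end{theorem}

\section{A finiteness theorem on transverse divisors}

\noindent
By a {\em divisor} of $K$ we mean a discrete valuation $E$ of rank one, trivial on $\CC$, whose residue field has transcendence degree $n-1$.
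Let $\pi$ be a uniformiser.
We say $E$ is {\em transverse} if $\delta\pi\neq0$ and the derivation $(\delta\pi)^{-1}\delta$ preserves the valuation ring $\mathcal O_E$.
In that case the constants of the completion form a coefficient field $\kappa_E$, the completion is $\kappa_E((\pi))$, and $\delta=\delta\pi\cdot d/d\pi$.

Put $e(E)=1-\ord_E(\delta\pi)$.
A transverse divisor is {\em movable} if $e(E)\geq1$, and is a {\em branch divisor} if $e(E)\geq2$.
For movable $E$ there is a unique $t$ of positive order in the completion with $\delta t=1$.
Its order is $e=e(E)$, so that $K$ embeds in $\kappa_E^{\alg}((t^{1/e}))$ with $\delta=d/dt$.
Branch divisors thus describe the movable algebraic branch points of the general solution.

A divisor with maximal ideal $\mathfrak m$ is movable exactly when, for all $0\neq f\in\mathfrak m$ and $a\in\mathcal O_E$, we have $\delta f\neq0$ and both $f/\delta f$ and $f\delta a/\delta f$ lie in $\mathfrak m$.
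This condition passes to subfields of finite index, and by the expansion in $t$ it passes to finite extensions.
So we may speak of the movable valuations of $K^{\alg}$.

\begin{theorem}
\label{finite}
A nonzero $f\in K$ has positive order at only finitely many transverse divisors.
\end{theorem}

In the language of foliations, only finitely many dicritical divisors lie over a given proper closed subset.
The proof does not use resolution of singularities of vector fields.

\begin{proof}
Suppose there are infinitely many, and fix a nonprincipal ultrafilter on this set, to which ``almost all'' will refer.
Let $\mathcal O\subseteq K$ be the valuation ring of the elements that lie in almost all $\mathcal O_E$, and put $w=(f/\delta f)\delta$.

For each $E$, embed $K$ in the field $P_E$ of Puiseux series in $f$ over $C_E:=\kappa_E^{\alg}$, so that $w=f\,d/df$.
We normalise orders by $\ord f=1$.
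A basis $\partial_1,\dots,\partial_{n-1}$ of the derivations of $C_E$ over $\CC$ acts on $P_E$ coefficientwise and commutes with $\partial_0:=w$.
Pairing with $\partial_0,\dots,\partial_{n-1}$ identifies $\Omega_{K/\CC}\otimes P_E$ with $P_E^n$, as one checks on a uniformiser and lifts of a transcendence basis of $\kappa_E$.

\smallskip
{\em Step 1. If $x\in\mathcal O$ has residue in $\CC$ at almost all $E$, then this residue is the same at almost all $E$.}

We may assume $x\notin\CC$.
Take a relation
\begin{equation}
\label{relation}
\sum_{j=0}^ra_j\,d(w^jx)=0\qquad(a_j\in K,\ a_r=1)
\end{equation}
in $\Omega_{K/\CC}$ with $r\geq1$ minimal.
The series $\partial_ix$ have positive order and are annihilated by $\sum a_jw^j$.
By minimality they span a space of dimension $r$ over $C_E$.
Choose a basis of it with distinct orders $\lambda_1,\dots,\lambda_r>0$.
Cramer's rule and the Vandermonde determinant show that $a_j\in\mathcal O_E$ and that $\sum a_jT^j$ reduces to $\prod(T-\lambda_i)$.
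Hence $a_j\in\mathcal O$, and $a_0$ is a unit.

By Zariski's local uniformisation, $\mathcal O$ is a directed union of smooth $\CC$-algebras.
So $\Omega_{\mathcal O/\CC}$ is torsion-free and~\eqref{relation} holds in it.
For $j\geq1$ the element $w^jx$ is in the maximal ideal of $\mathcal O$.
The residue $\bar x$ of $x$ therefore satisfies $d\bar x=0$, and so $\bar x\in\CC$, as required.

\smallskip
{\em Step 2. For $x\in K$ and each $j$, the $j$th exponent $q_j$ in the expansion of $x$, if there is one, is the same at almost all $E$.}

The order of a nonzero $y\in K$ is the residue of $wy/y$, so Step~1 applies to it.
Now use induction and $y=(w-q_1)\cdots(w-q_{j-1})x$.
Note also that if $q_j=a/a'$ with $a'>0$, then the residue of $y^{a'}/f^a$ is a nonzero rational multiple of a power of the $j$th coefficient of $x$.

\smallskip
{\em Step 3. If the sequence $(q_j)$ is infinite, then $q_j\to\infty$.}

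We adapt Kaplansky's argument on pseudo-convergent sequences; compare~\cite{GS}.
Work in the ultraproduct of the $P_E$, and let $x_j$ be the sum of the terms of $x$ that precede $f^{q_j}$.
For $Q\in\CC[T_0,\dots,T_n]$ write $Q(x)$ for $Q(x,wx,\dots,w^nx)$, and $Q_\alpha$ for the partial derivative of multi-index $\alpha$.
Call $Q$ {\em stable} if, for all large $j$,
$$\ord Q_\alpha(x)+|\alpha|q_j>\ord Q(x)\qquad\text{for all }\alpha\neq0.$$
Nonzero constants are stable.
There is a nonzero $Q$ with $Q(x)=0$, and it is not stable.
Choose a nonzero unstable $Q$ of least degree, and let $\beta$ be the least order of $Q_\alpha(x)$ with $|\alpha|=1$.
The nonzero first derivatives of $Q$ are stable.
So $\beta$ is finite, and for large $j$
$$\ord Q_\alpha(x)+|\alpha|q_j>\beta+q_j\qquad\text{whenever }|\alpha|\geq2.$$
As $Q$ is unstable and the $q_j$ increase strictly, $\beta+q_j<\ord Q(x)$ for all $j$.

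Expand $Q(x_j)$ about $x$ by Taylor's formula.
The linear term has order exactly $\beta+q_j$, unless $q_j$ is a root of a fixed nonzero polynomial.
Thus $\ord Q(x_j)=\beta+q_j$ for large $j$, and so $q_j\in\ZZ\beta+\sum_{i<j}\ZZ q_i$.
Since $\beta\in\QQ$ by Step~2, the $q_j$ have bounded denominators.

\smallskip
{\em Step 4.}
Let $z_1,\dots,z_n\in\mathcal O$ be a transcendence basis of $K$ over $\CC$, and put $J=\det(\partial_iz_j)\in P_E$.
By Liouville's formula, $wJ/J=\sum_j\partial(wz_j)/\partial z_j$, which is a fixed element of $K$.
By Step~1, $\ord J$ takes the same value $q$ at almost all $E$.

By Steps~2 and~3, the terms of $z_1,\dots,z_n$ with exponent at most $q$ are indexed by one finite set at almost all $E$.
Their coefficients generate a field of transcendence degree $n-1$ over $\CC$.
Indeed, otherwise we could choose $\partial_1$ to kill them all, and then $\ord J>q$.
The last remark in Step~2 now gives $u_1,\dots,u_{n-1}\in K$ whose residues are algebraically independent at almost all $E$.
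Each such $E$ restricts to the $f$-adic valuation of $\CC(u_1,\dots,u_{n-1})(f)$.
But that valuation has only finitely many extensions to $K$, a contradiction.
\end{proof}

\begin{corollary}
\label{branch}
$K$ has only finitely many branch divisors.
\end{corollary}

\begin{proof}
Choose a differential subalgebra $\CC[x_1,\dots,x_\ell]$ with fraction field $K$.
If no $x_i$ has a pole at the movable divisor $E$, then neither does any $\delta^jx_i$.
The expansions of the $x_i$ then involve only integer powers of $t$, so $e(E)=1$.
Now apply Theorem~\ref{finite} to each $1/x_i$.
\end{proof}

\section{Removing the ramification}

\noindent
Let $G$ be the group of differential automorphisms of $K^{\alg}$ over $k$, with the topology of pointwise convergence.
The subgroup $G_K=\Gal(K^{\alg}/K)$ is compact and open, and $G/G_K$ is the set of self-correspondences.

\begin{proposition}
\label{unramified}
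There is a compact normal subgroup $N$ of $G$ with the following property.
If $L$ is the fixed field of $N$ and $K_1=K\cap L$, then $[K:K_1]$ is finite, and $L/K_1$ is Galois and unramified at every movable divisor.
If $K$ has no branch divisors then $K_1=K$.
\end{proposition}

\begin{proof}
For a movable valuation $\nu$ of $K^{\alg}$, let $I_\nu$ be the group of those $g\in G$ that preserve its valuation ring and act trivially on its residue field $\kappa$.
Such a $g$ extends to a differential automorphism of $\bigcup_m\kappa((t^{1/m}))$ that preserves the valuation, by passing to completions.
It fixes $t$ and the constants $\kappa$, so it multiplies each $t^{1/m}$ by a root of unity.
Therefore
$$[I_\nu:I_\nu\cap G_K]\leq e(\nu|_K).$$

The set $\Omega=\bigcup_\nu I_\nu$ is symmetric and invariant under conjugation.
By Corollary~\ref{branch}, the $I_\nu$ that are not contained in $G_K$ fall into finitely many $G_K$-conjugacy classes.
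Hence $\overline\Omega$ is compact, and there is an $m$ with $\omega^m\in G_K$ for all $\omega\in\overline\Omega$.

We now use Dietzmann's argument, in the topological form due to U\v sakov and Wang~\cite{Wang}.
By compactness, $\Omega$ is covered by finitely many sets $\Omega_1,\dots,\Omega_c$ such that any product of $m$ elements of one $\Omega_i$ lies in $G_K$.
A word in $\Omega$ of length at least $cm$ has $m$ letters in some $\Omega_i$.
These can be moved to the right-hand end, at the cost of conjugating the other letters.
So the word can be shortened modulo $G_K$.
It follows that $\Omega$ generates a subgroup of the compact set $\overline\Omega^{\,cm}G_K$.

Let $N$ be the closure of this subgroup.
Then $NG_K$ is compact and open, and is the Galois group of $K^{\alg}$ over $K_1$.
Its inertia group at a movable $\nu$ is contained in $I_\nu$, and so in $N$.
If there are no branch divisors then $N\subseteq G_K$.
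\end{proof}

\section{A Lie group of symmetries}
\label{sec:lie}

\noindent
In this section and the next two we prove Theorem~\ref{main}.
So assume that $K/k$ is unfibred, that $G/G_K$ is infinite, and that the field $K_1$ of Proposition~\ref{unramified} is hyperbolic.
We must establish alternative~(1), which depends only on $K^{\alg}$.
We may therefore replace $K$ by $K_1$.
From now on $G$ denotes the former $G/N$, acting faithfully on $L$, and $G_K=\Gal(L/K)$.

\subsection{Uniform bounds}
Choose $b$ witnessing hyperbolicity and generating the field $k$ over $\CC$.
Let $A$ be the ring of tempered elements of $L$.
The differential field $\Frac(A\cap K)$ contains $k$ and is not algebraic over it, so $K$ is algebraic over $\Frac(A\cap K)$.
As $A\cap K$ is integrally closed in $K$, the two fields are equal.

Choose $s_0,\dots,s_\ell\in A\cap K$, including the entries of $b$, so that
$$U:=\spec\CC[s_0,\dots,s_\ell,s_0^{-1}]$$
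is a smooth model of $K$ on which $\delta$ is regular.
A complex affine differential algebra whose fraction field has constants $\CC$ has only finitely many prime differential ideals of height one~\cite[Theorem~6.1]{BLLM}.
So we may arrange that $U$ has no invariant prime divisors.
Every prime divisor of $U$ is then movable.
By Proposition~\ref{unramified} and purity of the branch locus, the normalisation of $U$ in any finite subextension of $L/K$ is \'etale over $U$.

For $x\in U$, and for points of covers lying over $x$, put
$$|x|=\max\big(|s_0(x)|,\dots,|s_\ell(x)|,|s_0(x)|^{-1}\big).$$

\begin{lemma}
\label{bound}
The integral closure of $\CC[U]$ in $L$ is $A[s_0^{-1}]$.
For each $s\in A$ there are $C$ and $m$ such that $|(gs)(x)|\leq C|x|^m$ for all $g\in G$ and all complex points $x$ of $A[s_0^{-1}]$.
\end{lemma}

\begin{proof}
The integral closure is contained in $A[s_0^{-1}]$ by Lemma~\ref{ring}.
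Since $\delta$ is polynomial in the coordinates of $U$, there are $c,m'>0$ such that the trajectory through any $x\in U$ exists on the disc of radius $r=c|x|^{-m'}$, and has coordinates bounded by $1/r$ there.
If the trajectory is Zariski dense, then each of its lifts to the tower of \'etale covers is an $r$-solution of $L$.
As there are no first integrals, this is the case for $x$ outside a countable union of proper subvarieties (see the proof of~\cite[Theorem~3.2]{BLLM}).
So on a dense set we have
$$|(gs)(x)|\leq\|gs\|_r=\|s\|_r\leq C|x|^m.$$
It follows that $gs$ has no poles over $U$, and that the inequality holds everywhere.
\end{proof}

\subsection{The manifold and the group}
Let $\widehat U=\Hom(A[s_0^{-1}],\CC)$.
This is a covering space of $U(\CC)$, in general disconnected, whose local sections are those along which every element of $A$ is holomorphic.
The group $G_K$ acts simply transitively on its fibres.
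The translates $g\widehat U\subseteq\Hom(A,\CC)$ are glued along open sets by holomorphic maps, and $A$ separates their points.
So their union is a Hausdorff complex manifold on which $G$ acts.
Let $M$ be one of its connected components.

Restriction embeds $A$ in the ring of holomorphic functions on $M$.
So the set $\widetilde U=M\cap\widehat U$ is the complement in $M$ of the hypersurface $s_0=0$.
In particular it is nonempty and connected, and hence is a component of $\widehat U$.
It follows that $G_K$ permutes the components of our manifold transitively.
Let $\Lambda$ be the stabiliser of $M$ in $G$, and let $\Gamma=\Lambda\cap G_K$.
Then
$$G=\Lambda G_K,\qquad M=\bigcup_{\lambda\in\Lambda}\lambda\widetilde U,\qquad U(\CC)=\Gamma\backslash\widetilde U.$$
The group $\Lambda$ acts faithfully on $M$, fixes the functions in $k$, and preserves the holomorphic vector field $\delta$.
It commensurates $\Gamma$, and $[\Lambda:\Gamma]$ is infinite.

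If $\Gamma'$ has finite index in $\Gamma$, then $\Gamma'\backslash\widetilde U$ is a finite \'etale cover of $U$.
We write $K(\Gamma')$ for its function field, viewed as a field of meromorphic functions on $M$.

By Lemma~\ref{bound} the functions $s_i\circ\lambda$ are locally uniformly bounded on $M$, so they and their derivatives are equicontinuous.
Thus
$$u:=\sup_{\lambda\in\Lambda}\ \frac12\log\Big(1+\sum_i|s_i\circ\lambda|^2\Big)$$
is a continuous $\Lambda$-invariant plurisubharmonic function, and on $U$ it satisfies
\begin{equation}
\label{growth}
\frac12\log\Big(1+\sum_i|s_i|^2\Big)\leq u\leq m\log|x|+C.
\end{equation}

\begin{proposition}
\label{lie}
The closure $H$ of $\Lambda$ in $\Aut(M)$ is a real Lie group of positive dimension, and $\Gamma$ is a lattice in $H$.
\end{proposition}

\begin{proof}
The formula $\sup_{i,\lambda}|d(s_i\circ\lambda)|$ defines a continuous $\Lambda$-invariant Finsler metric on $M$.
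It is nondegenerate because the $s_i$ immerse $\widetilde U$.
The isometry group of a connected locally compact metric space is locally compact and acts properly~\cite[I.4]{KN}.
So $H$ is a locally compact group of biholomorphisms that acts properly.
By Bochner and Montgomery~\cite{BM} it is a Lie group and acts smoothly.
The deck group $\Gamma$ is discrete in it.

The Monge-Amp\`ere measure $\mu=(dd^cu)^n$ is $H$-invariant and gives no mass to $M\setminus\widetilde U$.
The three functions in~\eqref{growth} extend to positively curved singular metrics on a single line bundle over a smooth compactification of $U$, and they are locally bounded on $U$.
For such metrics the total Monge-Amp\`ere mass on $U$ is finite, and a less singular metric has at least as much mass as a more singular one~\cite[\S1, Theorem~1.16]{BEGZ}.
The first function is strictly plurisubharmonic.
Hence $0<\mu(F)<\infty$, where $F\subset\widetilde U$ is a fundamental domain for $\Gamma$.

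Let $\eta$ be a left Haar measure on $H$, let $F'$ be a fundamental domain for $\Gamma\backslash H$, and let $B\subset M$ be compact with $\mu(B)>0$.
The group $\Gamma$ acts diagonally on $\{(h,x):x\in hB\}$.
Computing the measure of the quotient first with $F'$ and then with $F$ gives
$$\eta(F')\mu(B)=\int_F\eta\{h:x\in hB\}\,d\mu(x)\leq\mu(F)\,\eta\{h:hB\cap B\neq\emptyset\}<\infty.$$
So $\Gamma$ is a lattice.
Since it has infinite index, $H$ is not discrete.
\end{proof}

Note that $H$ preserves $u$ and $\delta$ and fixes $k$.
We regard the elements of its Lie algebra $\mathfrak h$ as holomorphic vector fields on $M$.
The group $\Gamma_0=\Gamma\cap H^0$ is a lattice in the identity component $H^0$, and $\Lambda\cap H^0$ is dense in $H^0$.

\section{Semisimplicity}

\noindent
Our aim here is to show that $H^0$ is semisimple and not compact.

\begin{lemma}
\label{fixed}
Let $0\neq\xi\in\mathfrak h$, and let $\Gamma'$ have finite index in $\Gamma$.
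\begin{itemize}
\item[(i)] Every $f\in K(\Gamma')$ with $\xi f=0$ is algebraic over $k$.
\item[(ii)] $\Gamma'$ does not fix $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\xi$ commutes with $\delta$, the elements that it kills form a differential field containing $k$.
This field cannot have transcendence degree $n$ over $\CC$, since $\xi\neq0$.
Part~(i) follows because $K/k$ is unfibred.

Suppose $\Gamma'$ fixes $\xi$.
Consider the space of $\Gamma'$-invariant holomorphic functions $f$ on $M$ for which the norm $\sup|f|e^{-u}$ is finite.
By~\eqref{growth} it is a finite-dimensional subspace of $K(\Gamma')$.
The flow of $\xi$ acts on it isometrically, and nontrivially because it contains the $s_i$.
So $\xi f=cf$ for some nonzero $f$ and some $c\in\CC^*$.
Then $f$ is transcendental over $k$, whereas $\delta f/f$ is algebraic over $k$ by~(i).
Thus $k^{\alg}(f)$ is a differential field of transcendence degree one over $k$, a contradiction.
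\end{proof}

\begin{lemma}
\label{torus}
$H$ has no nontrivial closed connected abelian subgroup $Z$ that is normalised by $\Gamma$ and for which $T=Z/(Z\cap\Gamma)$ is compact.
\end{lemma}

\begin{proof}
Suppose it has.
Then $\Gamma$ acts on the character group $\ZZ^r$ of the torus $T$.
For a character $\sigma$ consider the Fourier coefficients
$$s_{i,\sigma}(x)=\int_Ts_i(zx)\,\overline{\sigma(z)}\,dz.$$
These are holomorphic on $M$, have weight $\sigma$, and are bounded by $e^u$.
Let $\Sigma$ be the set of $\sigma$ for which some $s_{i,\sigma}$ is nonzero.
It is $\Gamma$-invariant.
It spans $\QQ^r$, since no nonzero vector field kills all the $s_i$.
Write $j\Sigma$ for the set of sums of $j$ elements of $\Sigma$.

{\em We claim that each $j\Sigma$ is a finite union of $\Gamma$-orbits.}
Fix concentric coordinate balls $V\Subset V'\Subset\widetilde U$, and let $\sigma\in j\Sigma$.
Multiplying Fourier coefficients, we get a nonzero holomorphic $f$ of weight $\sigma$ with $|f|\leq e^{ju}$.
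The function $\psi=\sup_{\gamma\in\Gamma}\log|f\circ\gamma|$ is plurisubharmonic on $U$ and is at most $jm\log|x|+O(1)$.
Such functions are positively curved metrics on a fixed line bundle over a compactification, and these form a compact family modulo constants~\cite{GZ}.
Hence
$$\sup_{V'}\psi\leq\sup_V\psi+C_j,$$
with $C_j$ independent of $f$.
So there is a translate $f'=f\circ\gamma$, of weight $\sigma'\in\Gamma\sigma$, with
$\sup_{V'}|f'|\leq 2e^{C_j}\sup_V|f'|$.

There is an $\epsilon>0$ such that the flow of any unit vector $\xi\in\operatorname{Lie}Z$, for the imaginary times $\pm i\epsilon$, carries $V$ into $V'$.
These flows multiply $|f'|$ by $e^{\pm\epsilon|d\sigma'(\xi)|}$.
Therefore $\epsilon|d\sigma'(\xi)|\leq C_j+\log2$ for all such $\xi$.
This leaves finitely many possibilities for $\sigma'$, and proves the claim.

Now fix a prime $p$.
Let $\overline\Gamma$ be the closure of the image of $\Gamma$ in $\operatorname{GL}_r(\ZZ_p)$, and let $\mathfrak l$ be its Lie algebra.
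If $\mathfrak l\QQ_p^r\neq\QQ_p^r$, then a subgroup of finite index in $\Gamma$ fixes a nonzero linear form on $\QQ_p^r$, and hence one on $\QQ^r$.
Such a form is an element of $\operatorname{Lie}Z$, contradicting Lemma~\ref{fixed}(ii).
So $\mathfrak l\QQ_p^r=\QQ_p^r$.

Choose a basis $\sigma_1,\dots,\sigma_r$ of $\QQ^r$ in $\Sigma$.
The map $\overline\Gamma^{\,r}\to\ZZ_p^r$ given by $(\gamma_i)\mapsto\sum\gamma_i\sigma_i$ is then a submersion at the identity.
So the closure of $r\Sigma$ contains a coset of some $p^a\ZZ_p^r$.
For $j=p^ar$, the closure of $j\Sigma$ therefore contains $p^a\ZZ_p^r$ itself.
But the $p$-adic norm is $\Gamma$-invariant, so by the claim it takes only finitely many values on $j\Sigma$.
This is a contradiction.
\end{proof}

\begin{proposition}
\label{semisimple}
$H^0$ is semisimple and not compact.
\end{proposition}

\begin{proof}
Suppose the solvable radical $R$ of $H^0$ is nontrivial, and let $P$ be the identity component of $\overline{\Gamma_0R}$.
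It is normalised by $\Gamma$, and it is solvable by Auslander's theorem~\cite[8.24]{Rag}.
Since $\Gamma_0$ is a lattice in every closed subgroup of $H^0$ that contains it, $\Gamma\cap P$ is a lattice in $P$.
By Mostow's theorem~\cite[Chapter~III]{Rag}, $\Gamma$ meets the nilradical $P'$ of $P$ in a cocompact lattice.
If the maximal compact subgroup of $P'$, which is a central torus, is nontrivial, let $Z$ be this torus.
Otherwise $P'$ is simply connected, and we let $Z$ be its centre, which $\Gamma$ meets cocompactly~\cite[Chapter~II]{Rag}.
Either way $Z$ contradicts Lemma~\ref{torus}.
So $H^0$ is semisimple.

Suppose $H^0$ is compact, so that $\Gamma_0$ is finite.
By the Jordan-Schur theorem, the dense subgroup $\Lambda\cap H^0$ has an element $\lambda$ of infinite order.
For $\gamma\in\Gamma\cap\lambda^{-1}\Gamma\lambda$, the commutator $\lambda\gamma\lambda^{-1}\gamma^{-1}$ lies in $\Gamma_0$.
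So a subgroup of finite index in $\Gamma$ centralises $\lambda$.
It then fixes the nonzero Lie algebra of $\overline{\langle\lambda\rangle}$, contradicting Lemma~\ref{fixed}(ii).
\end{proof}

\section{The proof of Theorem~\ref{main}}

\noindent
Let $\mathfrak s\neq0$ be the sum of the noncompact simple ideals of $\mathfrak h$, and let $\rho:H\to\Aut(\mathfrak s)$ be the adjoint action.
Put $S=\rho(H^0)=\Aut(\mathfrak s)^0$, and let $D$ be the symmetric space of $S$.
By the Borel density theorem and its corollaries~\cite[Chapter~V]{Rag}, $\rho(\Gamma_0)$ is a Zariski dense lattice in $S$ with discrete normaliser.
So there is a subgroup $\Gamma'$ of finite index in $\Gamma$ for which $\Delta=\rho(\Gamma')$ is a torsion-free lattice in $S$.
Its commensurator contains the dense group $\rho(\Lambda\cap H^0)$.
A lattice in $S$ with dense commensurator is arithmetic, by Margulis's theorem~\cite[Chapter~IX]{Margulis} applied to its irreducible factors.
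Thus $\Delta$ is arithmetic.

\subsection{The map to the symmetric space}
We use the following theorem of Mochizuki, which extends work of Corlette and of Jost and Zuo.
See~\cite[Part~5]{Mochizuki1} and the appendix to~\cite{Mochizuki2}.

\begin{fact}
\label{harmonic}
Given a smooth quasi-projective variety and a Zariski dense representation of its fundamental group in $S$, there is a unique equivariant pluriharmonic map from the universal cover to $D$ that is tame and purely imaginary at infinity.
These properties are preserved by pullback along algebraic morphisms.
\end{fact}

\begin{proposition}
\label{period}
$D$ is a bounded symmetric domain, and there is an $H$-equivariant holomorphic submersion $\Phi:M\to D$.
\end{proposition}

\begin{proof}
Fact~\ref{harmonic}, applied to $U'=\Gamma'\backslash\widetilde U$, gives $\Phi:\widetilde U\to D$.
Let $\lambda\in\Lambda$.
The quotient of $\widetilde U\cap\lambda^{-1}\widetilde U$ by $\Gamma'\cap\lambda^{-1}\Gamma'\lambda$ is Zariski open in a finite cover of $U$, and both the identity and $\lambda$ induce morphisms from it to $U'$.
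By uniqueness, $\Phi\circ\lambda=\rho(\lambda)\Phi$ on $\widetilde U\cap\lambda^{-1}\widetilde U$.
So $\Phi$ extends to a $\Lambda$-equivariant pluriharmonic map on $M$, and this is $H$-equivariant by continuity.
As $H^0$ is transitive on $D$, the map $\Phi$ is a smooth fibre bundle.
Its fibres are connected, because $M$ is connected and $D$ is simply connected.

What remains is an argument of Siu and Sampson, as in~\cite{CT}.
For a pluriharmonic map, $\partial\Phi:T^{1,0}M\to\Phi^*T_\CC D$ is a map of holomorphic bundles.
Its image at a point is an abelian subspace $\mathfrak a$ of $\mathfrak p_\CC$, where $\mathfrak s=\mathfrak k\oplus\mathfrak p$ is the Cartan decomposition at the image point.
Since $\Phi$ is a submersion, $\mathfrak a+\overline{\mathfrak a}=\mathfrak p_\CC$.
So $\mathfrak a\cap\overline{\mathfrak a}$ centralises $\mathfrak p_\CC$.
As $\mathfrak p_\CC$ generates $\mathfrak s_\CC$, this intersection is zero.

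Hence $\partial\Phi$ has constant rank, and $\ker d\Phi$ is the real bundle underlying the holomorphic bundle $\ker\partial\Phi$.
The fibres of $\Phi$ are therefore the leaves of a holomorphic foliation.
Its leaf space $D$ inherits an $H$-invariant complex structure for which $\Phi$ is holomorphic.
A symmetric space of noncompact type with an invariant complex structure is a bounded symmetric domain.
\end{proof}

\subsection{Identifying the equation}
Let $Y=\Delta\backslash D$.
A holomorphic map from a smooth quasi-projective variety to an arithmetic variety is algebraic~\cite{Borel}.
So $\Phi$ induces a morphism $U'\to Y$, that is, a point $y\in Y(K')$ where $K'=K(\Gamma')$.
We check the three conditions of Definition~\ref{modular}.

The point $y$ is not algebraic over $k$, since $H^0$ fixes $k$ but moves $\Phi$.
As $K/k$ is unfibred, this gives~(i).

The value of $\nabla_my$ at $x\in\widetilde U$ is the image in $J_mY$ of the $m$-jet of $\Phi$ along the trajectory through $x$.
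Replacing $x$ by $hx$, with $h\in H^0$, moves this jet by $\rho(h)$.
So the tuple $a_m=\chi_m(\nabla_my)$ from $K'$ is invariant under $H^0$.
By Lemma~\ref{fixed}(i) it is algebraic over $k$.

Let $e_m$ be the dimension of $\chi_m^{-1}(a_m)$.
It equals the dimension of the $S_\CC$-orbit of the jet at a general point $x$.
The vector fields in $\mathfrak h$ kill $k$, and their images span the tangent space of this orbit over $\CC$.
So $\nabla_my$ has transcendence degree at least $e_m$ over $k$.
On the other hand, the $m$-jet of every solution of $\chi=\chi(y)$ lies in $\chi_m^{-1}(a_m)$, and so has transcendence degree at most $e_m$.
This proves~(ii), and shows that $d=e_m$ for large $m$.

For~(iii), embed $K^{\alg}$ over $L$ in an algebraic closure of the field of meromorphic functions on $M$.
A differential automorphism $g$ of $K^{\alg}$ over $k$ agrees on $K$ with composition with some $\lambda\in\Lambda$.
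The $[\Gamma:\Gamma']$ extensions of this embedding to $K'$ are given by composition with $\gamma\lambda$ for $\gamma\in\Gamma$.
So $(y,gy)$ lies on the Hecke correspondence of some $\rho(\gamma\lambda)$.

Finally, $y$ is not constant, so the general trajectory has nonzero velocity in some irreducible factor $D_1$ of $D$.
If $\dim D_1\geq2$, then the isotropy group acts irreducibly on the tangent space of $\check D_1$ and contains the scalars.
The orbit of the $1$-jet then has dimension at least $\dim D_1+2\geq4$.
If $\dim D_1=1$, the orbit of the $2$-jet in this factor has dimension $3$, and each other factor adds to it.
So $d=3$ forces $\dim Y=1$.\qed

\section{Categoricity and the Poisson Dixmier-Moeglin equivalence}
\label{sec:poisson}

\noindent
Let $X$ be a strongly minimal set of order at least two defined over $\CC$, and let $K$ be generated over $\CC$ by a generic point of $X$.
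Call $X$ {\em strongly hyperbolic} if $K$ is hyperbolic and has no branch divisors, or if all the differential subfields of finite index in $K$ are hyperbolic.
Recall that $X$ is $\aleph_0$-categorical when each finite subset of $X$ has finite algebraic closure in $X$ over the field of definition.

\begin{corollary}
\label{categorical}
If $X$ is strongly hyperbolic, then $X$ is $\aleph_0$-categorical or $K/\CC$ is modular.
\end{corollary}

\begin{proof}
Since $X$ has order at least two and is defined over the constants, it is orthogonal to the constants and geometrically trivial (\cite{HS}; see~\cite[\S5]{CFN}).
In particular $X(\CC)$ is finite, and all other points of $X$ are generic.
By triviality, $X$ is $\aleph_0$-categorical exactly when only finitely many of its points are algebraic over a generic one.
That is, exactly when $K/\CC$ has finitely many self-correspondences.
Now apply Theorem~\ref{main}.
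\end{proof}

Let $(R,\delta)$ be a complex affine differential algebra.
Give $R^{\otimes m}$ the diagonal derivation.
Give $R^{\otimes m}[z]$ the Poisson bracket of~\cite[Proposition~5.2]{BLLM}, which vanishes on $R^{\otimes m}$ and has $\{a,z\}=\delta a$.

\begin{corollary}
Suppose $R$ has Krull dimension at least two, $\delta(R)$ generates the unit ideal, and the solution set $X$ of $(R,\delta)$ is strongly minimal and strongly hyperbolic.
Then exactly one of the following holds.
\begin{enumerate}
\item Every $R^{\otimes m}[z]$ has finitely many Poisson prime ideals and satisfies the Poisson Dixmier-Moeglin equivalence.
\item $\Frac(R)/\CC$ is modular, and the zero ideal of $(R\otimes R)[z]$ is Poisson rational but not Poisson locally closed.
\end{enumerate}
\end{corollary}

\begin{proof}
Every Poisson prime $P$ is extended from the prime differential ideal $P\cap R^{\otimes m}$.
Indeed, pass to the quotient by that ideal, on which $\delta$ is nonzero.
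A nonzero $f\in P$ of least degree in $z$ would have positive degree, and $\{a,f\}=\delta(a)\,df/dz$ would give one of smaller degree.

The prime differential ideals of $R^{\otimes m}$ correspond to the types over $\CC$ of $m$-tuples from $X$.
If $X$ is $\aleph_0$-categorical there are finitely many.
Every Poisson prime is then locally closed, and hence primitive and rational~\cite{Oh}.

Otherwise $\Frac(R)/\CC$ is modular by Corollary~\ref{categorical}, and has infinitely many self-correspondences.
These give infinitely many nonzero prime differential ideals of the same height in $R\otimes R$.
By strong minimality there are no other nonzero ones, since $X$ has no complex points.
If their intersection were nonzero, they would therefore all be minimal primes over it, which is impossible.
So $(0)$ is not locally closed.
It is rational because $X$ is orthogonal to the constants.
\end{proof}

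\section{An example of order two}

\noindent
The proof of Corollary~\ref{categorical} used that $X$ has finitely many algebraic points.
Over a nonconstant field this can fail for a trivial equation, already in order two.
By~\cite{FM} it cannot fail in order one.
The foliation used below is classical; compare Ghys's discussion of Jouanolou's theorem~\cite{Ghys}.

\begin{theorem}
\label{ball}
There is a geometrically trivial strongly minimal set of order two over $\CC(t)$ that has infinitely many points in $\CC(t)^{\alg}$.
In particular, it is not $\aleph_0$-categorical.
\end{theorem}

\begin{proof}
Consider the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2|z_3|^2$ over $F=\QQ(\sqrt2,i)$.
A neat arithmetic subgroup $\Delta$ of its special unitary group acts on the ball $\mathbb B^2$ with smooth projective quotient $Y$.
The lines meeting the ball lift to the leaves of an algebraic foliation $\mathcal F$ of the threefold $\mathbb P(TY)$.

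If $v\in F^3$ is a positive vector, then the stabiliser of the line $v^\perp$ is a cocompact lattice in $\operatorname{SU}(1,1)$, and so the corresponding leaf is compact.
These leaves are dense.
The Bott connection on the normal bundle of such a leaf has as monodromy the action of the stabiliser on the tangent space to the dual plane at $v^\perp$.
This is the standard representation of dimension two.
So no subgroup of finite index in the monodromy group fixes a line, and the group has no nontrivial unipotent elements.

Let $K$ be the function field of $\mathbb P(TY)$.
Choose a nonconstant $t\in\CC(Y)$ with $\CC(t)$ algebraically closed in $K$, and let $\delta$ be the derivation tangent to $\mathcal F$ with $\delta t=1$.
Let $p$ be the resulting type over $k=\CC(t)^{\alg}$, which has order two.
The compact leaves give a Zariski dense set of solutions in $k$.
So $p$ is finitely satisfiable in $k$, and is not isolated.

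No finite extension of $K$ carries a foliation of codimension one containing $\mathcal F$.
For otherwise, over a general one of our compact leaves, the normal bundle would have a horizontal line subbundle on a finite cover of a Zariski open set.
It follows that $K$ has constants $\CC$, and that $K^{\alg}$ has no differential subfield of transcendence degree one over $k$.
A finite rank type without proper fibrations is minimal or almost internal to the constants~\cite[Proposition~2.3]{MP}.
In the second case $p$ would be isolated, as it has no new constants.
So $p$ is minimal.

By~\cite[Theorem~6.1]{BLLM}, $K$ has an affine model $U$, with $t$ and $\delta$ regular, that has no invariant divisors.
Every solution in the generic fibre of $t:U\to\mathbb A^1$ is then algebraic over $k$ or realises $p$.
So the set $X$ of these solutions is strongly minimal, and $X(k)$ is infinite.

Suppose $X$ is not trivial.
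By~\cite{HS} it is nonorthogonal to a Manin kernel of order two, which must be that of a nonisotrivial elliptic curve $E$.
The isogeny class of $E$ is determined by $X$.
So $j(E)$ has countably many conjugates over $k$, and we may take $E$ over $k$.
There is a finite correspondence between $X$ and the Manin kernel, defined over $k$ together with finitely many independent generic points of the two sets.
Both sets have infinitely many $k$-points, so these parameters can be specialised to $k$.

Thus $\mathcal F$ and the foliation given by the Manin kernel have a common generically finite cover.
The normal connection of the latter along any algebraic leaf is pulled back from the Gauss-Manin connection of $E$.
Every subgroup of finite index in its monodromy group contains nontrivial unipotent elements.
This contradicts our description of the compact leaves.
\end{proof}

For $U$ as in this proof, the Poisson algebra $\CC[U][z]$ has Krull dimension four, and its zero ideal is Poisson rational but not Poisson locally closed.

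To classify all strongly minimal equations with infinitely many self-correspondences over the fields considered here, it remains to understand the second alternative of Theorem~\ref{main}.

\begin{question}
\label{open}
Is there a geometrically trivial strongly minimal equation that has infinitely many self-correspondences and is not hyperbolic?
\end{question}

\end{document}
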